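\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=blue]{hyperref}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmm}{Theorem}
\newtheorem{corr}[thmm]{Corollary}
\newtheorem{quest}[thmm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\im}{\operatorname{im}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Torsion in the first homology group of Peano continua in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a two-dimensional Peano continuum $X\subset\R^3$ with $\check H_1(X)=0$ and a loop that has order two in both $\pi_1(X)$ and $H_1(X)$. This disproves a conjecture of Conner, Herfort, Kent, and Pave\v si\'c on the homology shape kernel, and it shows that the fundamental group of a subset of $\R^3$ need not be torsion-free. For a variant of $X$, the homology shape kernel has $(\Z/2\Z)^{\N}$ as a direct summand.
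\end{abstract}

\maketitle

\setcounter{section}{1}
\section*{Introduction}

A Peano continuum can carry many singular homology classes that no map to a polyhedron detects. In degree one they form the \emph{homology shape kernel} $K$, the kernel of the natural map $H_1(X)\to\check H_1(X)$. Eda and Kawamura proved that this map is onto \cite{EK}. Conner, Herfort, Kent, and Pave\v si\'c recently proved that $K$ is cotorsion, and deduced that $H_1(X)\cong\check H_1(X)\oplus K$ when $\check H_1(X)$ is torsion-free \cite[Theorem 1]{CHKP}. For a Peano continuum in $\R^3$ this reads
\[H_1(X)\cong\Z^\lambda\oplus K\]
with $\lambda$ countable, and it remains to identify $K$. Guided by the computations for one-dimensional continua \cite{Eda16} and for the Griffiths space \cite{EF}, they conjectured that for every Peano continuum in $\R^3$ the group $K$ is either zero or isomorphic to $\Z^\N/\bigoplus_\N\Z$ \cite[Conjecture 3]{CHKP}.

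Both of these groups are torsion-free. The conjecture is therefore tied to an older question, which to our knowledge has remained open: can the first homology group or the fundamental group of a subset of $\R^3$ have torsion? See \cite{MO}. We show that both can.

\begin{thmm}[\ref{thm: main}]
There is a two-dimensional Peano continuum $X\subset\R^3$ with $\check H_1(X)=0$ such that $\pi_1(X)$ retracts onto a subgroup of order two. In particular, $\Z/2\Z$ is a direct summand of $H_1(X)=K$.
\end{thmm}

\begin{corr}
Conjecture 3 of \cite{CHKP} is false.
\end{corr}

Neither dimension in the theorem can be lowered, since fundamental groups of planar sets \cite{FZ} and of one-dimensional separable metric spaces \cite{CF} are torsion-free. So are those of open subsets of $\R^3$ \cite{Papa}. The conjecture fails for every value of $\lambda$, and the torsion subgroup can have the largest possible cardinality.

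\begin{thmm}[\ref{thm: large}]
For every countable cardinal $\lambda$ there is a Peano continuum in $\R^3$ whose first \v Cech homology group is $\Z^\lambda$ and whose homology shape kernel has $(\Z/2\Z)^\N$ as a direct summand.
\end{thmm}

The continuum $X$ is a wedge of three discs together with one infinitely long tube, which shrinks towards both of its ends. The tube follows a non-periodic simple line $\ell$ in a planar surface, and this is why $X$ embeds in $\R^3$. In Section \ref{Sec: construction} we find a simple line $x$ in a punctured projective plane that moves back and forth along $\ell$ without leaving it. Sending a strip about $x$ around the tube produces a loop $w$ with $w^2=1$. In Section \ref{Sec: homomorphisms} we show that $w$ is not nullhomologous, using the fact that $x$ returns arbitrarily close to itself with its two sides exchanged.

Several ingredients have precedents. The space is a non-periodic relative of the Hawaiian snails of \cite[Example 5.7]{Mel}. We use the calculus of infinite words of Eda \cite{Eda92} and of Cannon and Conner \cite{CC}. Defining a homomorphism by cutting reduced words into maximal subwords of a prescribed kind is a known technique, see for instance Corson \cite{Corson}. Non-orientable quadratic equations were used by Kharlampovich and Myasnikov to produce $2$-torsion in the abelianization of an infinite Cartesian power of a free group \cite{KM}.

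Our method depends on non-orientability and gives only elements of order two. We do not settle the following.

\begin{quest}
Can $\pi_1$ or $H_1$ of a subset of $\R^3$ contain an element of finite order greater than two?
\end{quest}

\section{Definitions and notations.}

\subsection*{Infinite words.}
A \emph{word} in the generators $z_n$, $n\in\Z$, is a linearly ordered set of \emph{positions} labelled by letters $z_n^{\pm1}$, with each letter used finitely often. A \emph{subword} is the restriction to an interval of positions. We write $u\equiv v$ if $u$ and $v$ are isomorphic as labelled orders. We write $u=v$ if, for every finite set of generators, deleting all other generators from $u$ and $v$ gives equal elements of the free group. The classes of words under $=$ form a group $\W$, the fundamental group of the Hawaiian earring \cite{CC,Eda92}. A word is \emph{reduced} if no nonempty subword equals $1$.

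\begin{lem}[{\cite[Theorem 1.4 and Corollary 1.7]{Eda92}}]\label{lem: Eda}
Each element of $\W$ is represented by a reduced word, unique up to $\equiv$. If $u$ and $v$ are reduced, then $u\equiv u_0d$ and $v\equiv d^{-1}v_0$ for some words $u_0,d,v_0$ with $u_0v_0$ reduced.
\end{lem}

\begin{lem}\label{lem: initial}
The reduced form of a word $u$ is obtained by deleting positions of $u$. Each of its initial segments is equal in $\W$ to an initial segment of $u$.
\end{lem}

\begin{proof}
Call a set $E$ of positions good if $u|_E=u$ and $(u|_E)_{\le j}=u_{\le j}$ for all $j\in E$. Finitely many generators occupy only finitely many positions, so the intersection of a chain of good sets is good. Let $E$ be a minimal good set. Then $u|_E$ is reduced, because deleting a trivial subword from it leaves a good set. If $E'$ is an initial segment of $E$, the same finiteness shows that $u|_{E'}$ equals the restriction of $u$ to $\{i\mid i\le j\text{ for some }j\in E'\}$.
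\end{proof}

\subsection*{Translations.}
Let $F$ be the free group on $p,q,r$, and let $\ell=(\ell_n)_{n\in\Z}$ be a sequence of letters from $\{p,q,r\}^{\pm1}$ with $\ell_{n+1}\neq\ell_n^{-1}$. It determines a line in the Cayley tree of $F$ with vertices $g_n$, where $g_0=1$ and $g_{n+1}=g_n\ell_n$.

\begin{defn}
For $g\in F$ we write $n\cdot g=n'$ if $g_ng=g_{n'}$. If $g_ng$ is not on the line, then $n\cdot g$ is undefined. Suppose that $n\cdot g$ is defined for every $z_n$ occurring in a word $u$. The \emph{translate} $u\cdot g$ is then obtained by replacing each $z_n$ by $z_{n\cdot g}$.
\end{defn}

Being a translate is an equivalence relation on words, and translates of reduced words are reduced. Since a line in a tree is convex, every translation is a composite of translations by single letters. We call $\ell$ \emph{aperiodic} if neither of its ends is eventually periodic.

\begin{lem}\label{lem: aperiodic}
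Let $\ell$ be aperiodic.
\begin{enumerate}
\item If $n\cdot g^j$ is defined for all $j\geq0$, then $g=1$.
\item A word with infinitely many positions has only finitely many translates.
\end{enumerate}
\end{lem}

\begin{proof}
If $g\ne1$, the reduced forms of $g^j$ converge to an eventually periodic infinite sequence. In (1) this sequence could be read along $\ell$ from $n$, forwards or backwards, which is impossible.

A word as in (2) involves three distinct indices. If infinitely many $g$ were defined on all three, K\"onig's lemma would give an infinite reduced sequence that can be read along $\ell$ from each of them. Two of the three readings go in the same direction, so that end of $\ell$ would be eventually periodic.
\end{proof}

\subsection*{Discs with bands.}
We use two surfaces, each made by attaching bands $[0,1]\times[0,1]$ to a round disc $D$ along their \emph{ends} $\{0,1\}\times[0,1]$. The two ends of each band are consecutive on $\partial D$, and the oriented cores of the bands give a free basis of the fundamental group.

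The planar surface $S$ has three untwisted bands $p,q,r$, so that $\pi_1(S)=F$. We order and orient them so that the boundary curves are
\[p,\quad q,\quad r,\quad pqr^{-1}.\]
The surface $N$ has six untwisted bands $p_i,q_i,r_i$ $(i=1,2)$ and one half-twisted band $m$, arranged so that the boundary curves are
\[p_i,\quad q_i,\quad r_i,\quad \partial=p_2q_2r_2^{-1}\,p_1q_1r_1^{-1}\,m^2.\]
Thus $N$ is a projective plane with seven holes. Put $\Pi=\pi_1(N)$, and let $\rho\colon\Pi\to F$ be the homomorphism that erases subscripts and sends $m$ to $1$. An element of $\Pi$ is \emph{odd} or \emph{even} according to its exponent sum in $m$.

Call an automorphism of $F$ or $\Pi$ \emph{geometric} if it permutes the conjugacy classes of the boundary curves up to inversion. By the Dehn--Nielsen--Baer theorem for compact surfaces with boundary, orientable or not, a geometric automorphism is induced by a homeomorphism up to conjugation \cite[Theorems 5.7.1 and 5.7.2]{ZVC}. Hence it takes classes of simple closed curves to classes of simple closed curves.

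\begin{defn}
A \emph{simple line} on $\Sigma\in\{S,N\}$ is a sequence $x=(x_i)_{i\in\Z}$ of generators of $\pi_1(\Sigma)$ and their inverses such that every finite segment of $x$ is a subword of a cyclically reduced word representing a simple closed curve.
\end{defn}

\begin{lem}\label{lem: drawing}
Let $x$ be a simple line on $\Sigma$. There is a continuous injection $\gamma\colon\R\times[0,1]\to\Sigma$ with the following properties for all $i\in\Z$.
\begin{enumerate}
\item It maps $[2i+1,2i+2]\times[0,1]$, affinely in each coordinate, onto a \emph{strip} $[0,1]\times J_i$ of the band named by $x_i$, crossing the band in the direction given by $x_i$.
\item It maps $[2i,2i+1]\times[0,1]$ onto the convex hull $D_i\subset D$ of the two arcs of $\partial D$ in which strip $i-1$ ends and strip $i$ begins.
\end{enumerate}
\end{lem}

\begin{proof}
Isotope a simple closed curve so that it crosses the bands parallel to their cores, and does so as few times as possible. None of its arcs in $D$ has both endpoints on one band end, since an innermost such arc could be pushed through the band. The curve therefore spells its cyclically reduced word.

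It follows that, for each $n$, the indices $|i|\le n$ can be ordered across their bands so that the chords of $D$ joining consecutive indices do not cross. K\"onig's lemma gives such orders for all indices at once. Every countable linear order is realized by a family of disjoint nondegenerate closed intervals in $(0,1)$, and we choose the $J_i$ in this way. The hulls $D_i$ are pairwise disjoint because their pairs of arcs are disjoint and unlinked. Now parametrize the strips and hulls one after another.
\end{proof}

\begin{lem}\label{lem: side}
In Lemma \ref{lem: drawing}, suppose that $x$ is not periodic and that the strips $i\neq i'$ lie in the same band. There is a number $d$ such that, whenever $x_{i''+j}=x_{i+j}$ for all $|j|\le d$, the strips $i''$ and $i$ lie on the same side of the strip $i'$ in that band.
\end{lem}

\begin{proof}
Follow $\gamma$ from the strips $i$ and $i'$ simultaneously, leaving the band through one end and then through the other. If the two itineraries always agreed, then either $x$ would be periodic or $x_{i+j}=x_{i'-j}^{-1}$ would hold for all $j$. The latter is impossible because $x$ is reduced.

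So, after finitely many steps in some direction, the two paths enter $D$ through one band end and leave through two other, distinct band ends. As they are disjoint, the cyclic order of these three ends determines their order on entering. This in turn determines their order along the preceding parallel stretch. Only finitely many letters near $x_i$ were used, so the same reasoning applies to $i''$.
\end{proof}

\section{Main Construction}\label{Sec: construction}

Sections \ref{sub: automorphisms}--\ref{sub: lines} prove the following proposition. In Sections \ref{sub: continuum} and \ref{sub: loop} we build the continuum from $\ell$ and the loop from $x$.

\begin{prop}\label{prop: lines}
There are an aperiodic simple line $\ell$ on $S$, a simple line $x$ on $N$, a function $h\colon\Z\to\Z$, and positive integers $s_k,t_k$ tending to infinity such that the following hold.
\begin{enumerate}
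\item[(a)] $h(i+1)=h(i)\cdot\rho(x_i)$ for all $i$, and $h(i)\to\pm\infty$ as $i\to\pm\infty$.
\item[(b)] For fixed $i,n\in\Z$ and all sufficiently large $k$,
\[x_{i+s_k}=x_i,\qquad \ell_{n+t_k}=\ell_n,\qquad \{h\geq n+t_k\}=s_k+\{h\geq n\}.\]
\item[(c)] The element $x_0x_1\cdots x_{s_k-1}$ is odd for every $k$.
\end{enumerate}
\end{prop}

We call $h(i)$ the \emph{height} at time $i$. Note that $x$ cannot be periodic: a period $d$ would give $h(jd)=h(0)\cdot g^j$ with $g=\rho(x_0\cdots x_{d-1})$, contradicting (a) and Lemma \ref{lem: aperiodic}(1).

\subsection{Geometric automorphisms}\label{sub: automorphisms}
The automorphism
\[\sigma\colon\quad p\mapsto(pq)^5r(pq)^{-5},\qquad q\mapsto q^{-1},\qquad r\mapsto p\]
of $F$ takes $pqr^{-1}$ to a conjugate of its inverse, so it is geometric. Likewise the automorphism
\[\iota\colon\quad p_i\mapsto r_{3-i},\qquad q_i\mapsto q_{3-i}^{-1},\qquad r_i\mapsto p_{3-i},\qquad m\mapsto m^{-1}\]
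of $\Pi$ takes $\partial$ to a conjugate of $\partial^{-1}$ and is geometric.

For three symbols $C_1,C_2,M$, put $L=C_1M$, $\delta=C_2L^2$, $\omega=C_2C_1M^2$, and
\begin{equation}\label{eq: words}
\begin{aligned}
G&=C_1^3L^{-1}C_2^{-1}L^{-1},&\qquad U_1&=C_1^2L^{-1}C_2^{-1}L\,\omega\,C_2C_1,\\
G'&=L\,\omega\,\delta^{-1},& U_2&=L^2\omega\,C_2.
\end{aligned}
\end{equation}

\begin{lem}\label{lem: tau}
Evaluate \eqref{eq: words} at $C_i=p_iq_i$ and $M=m$. There is a geometric automorphism $\tau$ of $\Pi$ with $\tau(m)=G'$ and
\begin{align*}
\tau(p_1)&=G^{-1}p_1G,&\tau(q_1)&=G^{-1}q_1G,&\tau(r_1)&=G^{-1}U_1r_1U_1^{-1}G,\\
\tau(p_2)&=p_2,&\tau(q_2)&=q_2,&\tau(r_2)&=U_2r_2U_2^{-1}.
\end{align*}
\end{lem}

\begin{proof}
Let $C'=L^{-1}C_1L$, $E_1=C_2C_1r_1C_1^{-1}C_2^{-1}$, and $E_2=C_2r_2C_2^{-1}$. Then
\[m=LC'^{-1},\qquad \omega=\delta C'^{-1},\qquad \partial=E_2^{-1}E_1^{-1}\omega,\]
and $\Pi$ is the free product of
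\[\Pi_1=\langle p_2,q_2,L\rangle,\qquad \Pi_2=L^{-1}\langle p_1,q_1\rangle L,\qquad \Pi_3=\langle E_1,E_2\rangle.\]
Define $\tau$ on these factors by $y\mapsto gyg^{-1}$, with $g=1$, $g=\delta C'^{-3}$, and $g=\delta\omega$ respectively. Since $\delta\in\Pi_1$, $C'\in\Pi_2$, and $\delta\omega\in\Pi_1*\Pi_2$, this is an automorphism.

From $\tau(C')=\delta C'\delta^{-1}$ we get $\tau(m)=L\omega\delta^{-1}$ and $\tau(\omega)=\delta\omega\delta^{-1}$. Hence $\tau(\partial)=(\delta\omega)\,\partial\,(\delta\omega)^{-1}$. The remaining formulas follow from
\[G=LC'^3\delta^{-1}L^{-1},\qquad U_1=C_1^{-1}G\,C_2^{-1}\delta\omega\,C_2C_1,\qquad U_2=C_2^{-1}\delta\omega\,C_2.\]
Thus $\tau$ preserves the conjugacy class of each boundary curve.
\end{proof}

\subsection{Constructing nested words}
At each stage $k\geq0$ we define letters $P,Q,R$ and elements $a,b$ of $F$. We also define letters $P_i,Q_i,R_i$ and elements $a_i,b_i,e_i,M$ of $\Pi$, for $i=1,2$. The stage is left out of the notation, and a superscript $+$ refers to the next stage.

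At stage $0$ each capital letter, including $M$, is the corresponding lower case generator, and $a,b,a_i,b_i,e_i$ are trivial. At any stage put
\[c=aPa^{-1}Q,\qquad c_i=a_iP_ia_i^{-1}Q_i,\qquad C_i=e_i^{-1}c_ie_i,\]
and evaluate \eqref{eq: words} at these $C_1,C_2,M$. With $j=3-i$, the next stage is given by
\begin{gather*}
(P^+,Q^+,R^+)=(R,Q^{-1},P),\qquad a^+=c^5b,\qquad b^+=a,\\
(P_i^+,Q_i^+,R_i^+)=(R_j,Q_j^{-1},P_j),\qquad a_i^+=e_jU_je_j^{-1}b_j,\qquad b_i^+=a_j,\\
e_1^+=e_2,\qquad e_2^+=e_1G,\qquad M^+=G'^{-1}.
\end{gather*}
These rules describe the iterates of $\sigma$ and $\tau\iota$. Indeed, induction using Lemma \ref{lem: tau} shows that at stage $k$
\begin{align*}
\sigma^k(p,q,r)&=(aPa^{-1},\ Q,\ bRb^{-1}),\\
(\tau\iota)^k(p_i,q_i,r_i)&=e_i^{-1}\,(a_iP_ia_i^{-1},\ Q_i,\ b_iR_ib_i^{-1})\,e_i,\qquad (\tau\iota)^k(m)=M.
\end{align*}
The elements $pq$ and $p_1q_1$ represent simple closed curves. Hence so do $c=\sigma^k(pq)$ and $c_1$, which is conjugate to $(\tau\iota)^k(p_1q_1)$.

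By induction, each of $a,b,c$ is a possibly empty product of two-letter words $Zq^{\pm1}$ with $Z\in\{p,r\}^{\pm1}$. Thus every positive product of $a,b,c$ is cyclically reduced as written, and the length of $a$ tends to infinity with $k$. Also $M$ is always odd, since the $C_i$ are even and $G'$ has odd exponent sum in $M$.

\begin{defn}
Let $y\in F$ be a reduced word and $Y$ a finite word in the generators of $\Pi$. We say that $Y$ \emph{stays in} $y$ if, for every prefix $Y'$ of $Y$, the element $\rho(Y')$ is a prefix of $y$. If moreover $\rho(Y)=y$, then $Y$ \emph{covers} $y$. If $Y$ stays in $y$ and $\rho(Y)=1$, then $Y$ is an \emph{excursion in} $y$.
\end{defn}

These properties survive free reduction of $Y$, and we apply them to elements of $\Pi$ through their reduced words. If $Y$ covers $y$, then $Y^{-1}$ covers $y^{-1}$. The inverse of an excursion in $y$ is an excursion in $y$.

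\begin{lem}\label{lem: covers}
At every stage, $a_i$ covers $a$, $b_i$ covers $b$, and $e_1,e_2,M$ are excursions in $a$.
\end{lem}

\begin{proof}
This is clear at stage $0$. Assume it at some stage, so that $c_i$ covers $c$. Consider the segment from $1$ to $c^5$ in the Cayley tree of $F$, and let $0\le n\le4$. The word $c_i$ leads from $c^n$ to $c^{n+1}$ inside this segment, and $c_i^{-1}$ leads back. Since $a$ is a prefix of $c$, each of $e_i^{\pm1}$ and $M^{\pm1}$ leads from $c^n$ to itself inside the segment. Consequently a word in $C_1,C_2,M$ stays in $c^5$, provided that the running total of the exponents of $C_1$ and $C_2$ remains in $[0,4]$.

Write $U_j=U_j'C_j$. In \eqref{eq: words}, the successive exponents of $C_1$ and $C_2$ have signs
\[G,\,G'\colon\ {+}{+}{+}{-}{-}{-},\qquad U_1'\colon\ {+}{+}{-}{-}{+}{+}{+}{+},\qquad U_2'\colon\ {+}{+}{+}{+}.\]
So $G$ and $G'$ are excursions in $c^5$, and $e_jU_je_j^{-1}=(e_jU_j'e_j^{-1})c_j$ covers $c^5$. The assertion at the next stage follows, because $a$ and $c^5$ are prefixes of $a^+=c^5b$.
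\end{proof}

\subsection{Constructing the lines}\label{sub: lines}

\begin{proof}[Proof of Proposition \ref{prop: lines}]
At each stage put $Y=P_1a_1^{-1}Q_1$ and $y=Pa^{-1}Q$. Then $Y$ covers $y$, $c_1=a_1Y$, and $c=ay$. Substituting $U_2=C_1MC_1M\omega C_2$ into the definition of $a_1^+$ gives
\begin{equation}\label{eq: nested}
\begin{array}{ccccccc}
(Y^+)^{-1}&=&(Q_2e_2e_1^{-1}a_1)&Y&(e_1Me_1^{-1}a_1)&Y&(e_1M\omega e_2^{-1}c_2b_2R_2^{-1}),\\[2pt]
(y^+)^{-1}&=&(Qa)&y&(a)&y&(c^3bR^{-1}).
\end{array}
\end{equation}
The lower row is reduced. By Lemma \ref{lem: covers} and its proof, each upper factor covers the factor below it.

If a word covers $y'$ and its first or last letter is not $m^{\pm1}$, then $\rho$ sends that letter to the first or last letter of $y'$, respectively. So two reduced words that cover consecutive pieces of a reduced word can cancel only if both letters at the junction are $m^{\pm1}$. It follows that $Y$ is reduced and that $a_1Y$ is cyclically reduced. It also follows that the upper row of \eqref{eq: nested} is reduced once each of its five factors has been reduced.

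Let $\mu$ be the reduced form of $e_1Me_1^{-1}a_1$. The word $Y\mu$ is odd, because $M$ is. Write $Y_k,y_k,\mu_k$ for the words at stage $2k$. Apply \eqref{eq: nested} at stage $2k+1$ and invert it. Then apply \eqref{eq: nested} at stage $2k$ to the inverse of the first displayed copy of $Y$. We obtain reduced factorizations
\begin{equation}\label{eq: two steps}
Y_{k+1}\equiv\alpha\,Y_k\,\mu_k\,Y_k\,\beta,\qquad y_{k+1}\equiv\alpha'\,y_k\,a\,y_k\,\beta',
\end{equation}
where $a$ is taken at stage $2k$. Each factor of $Y_{k+1}$ covers the corresponding factor of $y_{k+1}$. Both $\alpha'$ and $\beta'$ contain $(a^+)^{-1}$, and hence both contain $a$ and $a^{-1}$.

Identify $Y_k$ and $y_k$ with their first displayed copies in \eqref{eq: two steps}. The increasing unions are bi-infinite sequences $x$ and $\ell$, which we index so that $Y_0=x_0x_1$ and $y_0=\ell_0\ell_1$. They are simple lines, because $Y$ and $y$ are subwords of the cyclically reduced words $c_1$ and $c$.

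Each end of $\ell$ contains, arbitrarily far out, arbitrarily long words together with their inverses. If that end were eventually periodic, its period would be a cyclic permutation of its own inverse. No nontrivial element of a free group is conjugate to its inverse, so $\ell$ is aperiodic.

By the covering property, the path traced by $\rho(x)$ in the Cayley tree, placed at $1$ at time $0$, remains on the line determined by $\ell$. Let $g_{h(i)}$ be its location at time $i$, that is, just before the letter $x_i$ is read. Suppose that $Y_k$ occupies the times $[i_k,i_k']$ and that $y_k$ occupies the heights $[n_k,n_k']$. Both families of intervals exhaust $\Z$. We have $h(i)\le n_k$ for $i\le i_k$, and $h(i)\geq n_k'$ for $i\geq i_k'$. This proves (a).

Let $s_k$ and $t_k$ be the lengths of $Y_k\mu_k$ and $y_ka$. The second copies of $Y_k$ and $y_k$ in \eqref{eq: two steps} are the first copies shifted by $s_k$ and $t_k$. Hence $h(i+s_k)-t_k$ equals $h(i)$ for $i\in[i_k,i_k']$, is at most $n_k$ for $i\le i_k$, and is at least $n_k'$ for $i\geq i_k'$. This proves (b). Finally, $x_0\cdots x_{s_k-1}$ is a cyclic permutation of $Y_k\mu_k$, which proves (c).
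\end{proof}

\subsection{Constructing the continuum}\label{sub: continuum}
Fix the data of Proposition \ref{prop: lines} from now on. Let $B\subset\R^2=\R^2\times\{0\}$ be a wedge of three discs at a common boundary point $o$, and let $\Gamma$ be the rose formed by their boundary circles. Realize $S$ as a regular neighborhood of $\Gamma$ in $\R^2$. Shrinking $D$ and thinning the bands gives a homotopy $\kappa_\theta\colon S\to\R^2$, $\theta\in[0,1]$, with the following properties. For $\theta>0$ the map $\kappa_\theta$ is injective. The map $\kappa_0$ sends $D$ to $o$ and maps each band onto its petal of $\Gamma$ through the first coordinate.

Let $\gamma\colon\R\times[0,1]\to S$ be given by Lemma \ref{lem: drawing} for the line $\ell$. Define
\begin{equation}\label{eq: tube}
T(\xi,\eta)=\bigl(\kappa_\theta(\gamma(\xi,\eta)),\,\theta\bigr)\in\R^3,\qquad\text{where }\theta=\eta(1-\eta)e^{-|\xi|},
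\end{equation}
and put $X=B\cup\im(T)$.

\begin{lem}\label{lem: group}
The space $X$ is a two-dimensional Peano continuum. The group $\pi_1(X,o)$ is the quotient of $\W$ by the relations $u=u\cdot Z$, where $Z\in\{p,q,r\}$ and $u$ is any word for which $u\cdot Z$ is defined. Moreover $\check H_1(X)=0$.
\end{lem}

\begin{proof}
The map $T$ sends $\R\times(0,1)$ injectively into the open upper half-space. The path $T(\xi,0)=T(\xi,1)$ runs along $\ell$ in $\Gamma$, pausing at $o$ for $\xi\in[2n,2n+1]$. By uniform continuity of $\kappa$, the diameter of the circle $T(\{\xi\}\times[0,1])$ tends to $0$ as $|\xi|\to\infty$.

Thus $V=\bigcup_nT([2n,2n+1]\times[0,1])$ is a shrinking wedge of annuli, each with a spanning arc collapsed to $o$. It deformation retracts to the Hawaiian earring with loops $z_n=T(2n,\cdot)$, so $\pi_1(V,o)=\W$.

For $Z\in\{p,q,r\}$, let $\mathbb H_Z$ be a shrinking wedge with one circle for each $n$ such that $\ell_n=Z^{\pm1}$. The petal $Z$ and the pieces of tube along it form a continuous image of $\mathbb H_Z\times[0,1]$. We get a continuous bijection onto $\Gamma\cup\im(T)$ from the compact space obtained by attaching these three cylinders to $V$ along their ends. It is therefore a homeomorphism. So $X$ is a finite union of Peano continua containing $o$, and is a Peano continuum. It is two-dimensional by the countable closed sum theorem.

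The $0$-end of $\mathbb H_Z\times[0,1]$ has one circle in the class $z_n$ for each $n$ such that $n\cdot Z$ is defined. The corresponding circle of the $1$-end is in the class $z_{n\cdot Z}$. The product collars supply the open sets needed for van Kampen's theorem, as for any graph of spaces. The cylinder therefore contributes a generator $Z$ and the relations $Z^{-1}uZ=u\cdot Z$. The three discs of $B$ then kill $p,q,r$.

A map from $X$ to a finite polyhedron kills all sufficiently small loops at $o$. So it kills all words that avoid a certain finite set of generators. All the $z_n$ are equal in $\pi_1(X,o)$, so it kills those generators too, and hence all of $\pi_1(X,o)$. Thus $H_1(X)\to\check H_1(X)$ is zero. This map is onto by \cite{EK}.
\end{proof}

\subsection{Constructing the loop}\label{sub: loop}
Now apply Lemma \ref{lem: drawing} to the line $x$ on $N$. Each hull $D_i$ meets $\partial D$ in two arcs. Label each of them $z_{h(i)}$ if the second coordinate of $\R\times[0,1]$ increases counterclockwise along it, and $z_{h(i)}^{-1}$ otherwise. The two arcs of $D_i$ get opposite signs. By (a), each letter is used finitely often.

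For each band $Z$ of $N$, let $u_Z$ and $u_Z'$ be the words read counterclockwise along its initial and terminal ends. Define
\[w=u_m.\]
The positions of $w$ are the elements of $I=\{i\mid x_i=m^{\pm1}\}$, ordered across the band $m$. Position $i$ carries the letter $z_{h(i)}^{\pm1}$.

\begin{lem}\label{lem: square}
In $\pi_1(X,o)$ we have $w^2=1$.
\end{lem}

\begin{proof}
The word read once around $\partial D$ equals $1$ in $\W$. Indeed, after restricting to finitely many generators, the disjoint hulls pair its letters with their inverses without crossings, and such a finite word freely reduces to the empty word.

By (a), the index at the terminal end of any strip in the band $Z$ is obtained from the index at its initial end by applying $\rho(Z)$. Passing from one end of a band to the other reverses the counterclockwise direction if the band is untwisted, and preserves it if the band is half-twisted. Hence
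\[u_Z'\equiv\bigl(u_Z\cdot\rho(Z)\bigr)^{-1}\quad\text{for }Z\neq m,\qquad u_m'\equiv u_m.\]
The two ends of each band are consecutive on $\partial D$. By Lemma \ref{lem: group}, each untwisted band contributes $1$ to the product in $\pi_1(X,o)$. What remains is $w^2$.
\end{proof}

\section{Translation invariant homomorphisms}\label{Sec: homomorphisms}

To detect $w$ we need a homomorphism $\W\to\Z/2\Z$ that is invariant under translations. We first define it on a subgroup by counting letters, and then extend it using aperiodicity. Both steps use the axiom of choice.

Let $\epsilon_n\colon\W\to\Z/2\Z$ be the exponent sum of $z_n$ modulo $2$.

\begin{defn}
An element $u\in\W$ is \emph{balanced} if, for all but finitely many $n$, the equality $\epsilon_{n+t_k}(u)=\epsilon_n(u)$ holds for all sufficiently large $k$ (depending on $n$).
\end{defn}

The balanced elements form a subgroup that contains the finite words. Fix a nonprincipal ultrafilter $\mathcal U$ on $\N$ and put
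\[\phi_n(u)=\lim_{k\to\mathcal U}\ \sum_{n\le j<n+t_k}\epsilon_j(u).\]
If $u$ is balanced, then $\phi_{n+1}(u)=\phi_n(u)$ for all large $n$. Let $\phi(u)$ be this eventual value as $n\to+\infty$. Then $\phi$ is a homomorphism on the balanced elements, and it vanishes on finite words.

\begin{lem}\label{lem: invariant}
If $u$ is balanced and $u\cdot g$ is defined, then $u\cdot g$ is balanced and $\phi(u\cdot g)=\phi(u)$.
\end{lem}

\begin{proof}
We may assume that $g$ is a single letter. The value $\epsilon_n(u\cdot g)$ is $\epsilon_{n\cdot g^{-1}}(u)$ if $n\cdot g^{-1}$ is defined, and is $0$ otherwise. By (b), for fixed $n$ and large $k$ we have
\[(n+t_k)\cdot g^{\pm1}=n\cdot g^{\pm1}+t_k,\]
with one side defined exactly when the other is. So $u\cdot g$ is balanced.

The sums over $[n,n+t_k)$ for $u$ and for $u\cdot g$ differ by the terms $\epsilon_j(u)$ for which $g$ moves $j$ into or out of this interval. Only $j\in\{n-1,n\}$ can cross its lower boundary. For large $k$, such a $j$ does so exactly when $j+t_k$ crosses the upper boundary. If $n$ is large and then $k$ is large, these terms cancel in pairs.
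\end{proof}

\begin{lem}\label{lem: w}
Every initial segment of $w$ is balanced, and $\phi(w)=1$.
\end{lem}

\begin{proof}
Let $I'$ be an initial segment of $I$ in the order across the band. Then $\epsilon_n(w|_{I'})$ is the parity of $|I'\cap h^{-1}(n)|$. We exclude at most two values of $n$: the heights of the greatest element of $I'$ and of the least element of $I\setminus I'$, if these elements exist. Fix any other $n$.

By (b), for large $k$ the map $i\mapsto i+s_k$ is a bijection from the finite set $I\cap h^{-1}(n)$ onto $I\cap h^{-1}(n+t_k)$. If such an $i$ lies in $I'$, then it precedes some $i'\in I'$. By Lemma \ref{lem: side} and (b), $i+s_k$ also precedes $i'$ for large $k$, so it lies in $I'$. In the same way, $i\notin I'$ implies $i+s_k\notin I'$ for large $k$. Hence $w|_{I'}$ is balanced.

Now fix any $n$. By (a), we have $\{h\geq n\}=[0,\infty)\mathbin{\triangle}E$ for some finite set $E\subset\Z$. By (b), for large $k$,
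\[\{n\le h<n+t_k\}=[0,s_k)\mathbin{\triangle}E\mathbin{\triangle}(s_k+E),\]
and $I$ meets $E$ and $s_k+E$ in equally many points. Therefore
\[\sum_{n\le j<n+t_k}\epsilon_j(w)=|I\cap[0,s_k)|\pmod 2.\]
This is $1$ by (c).
\end{proof}

Let $\A$ be the set of reduced words all of whose subwords are balanced. It contains the finite reduced words. It is closed under subwords, inverses, translates, and those concatenations that are reduced. By Lemmas \ref{lem: initial} and \ref{lem: w}, it contains the reduced form of $w$.

\begin{prop}\label{prop: extension}
There is a homomorphism $\Phi\colon\W\to\Z/2\Z$ that agrees with $\phi$ on $\A$ and satisfies $\Phi(u\cdot g)=\Phi(u)$ whenever $u\cdot g$ is defined.
\end{prop}

\begin{proof}
Let $\A^+$ be the set of reduced words $u$ such that every subword of $u$ with a first and a last letter lies in $\A$. Put $\psi=\phi|_\A$. We extend $\psi$ in three steps.

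\smallskip
\emph{Step 1: rays.} A \emph{ray} is a word in $\A^+\setminus\A$ that has a first letter. A \emph{tail} of a ray $u$ is a subword $u_{\geq j}$, where $j$ is a position. The word $u_{<j}$ lies in $\A$, so every tail is again a ray.

Distinct tails of a ray are never translates of each other. For suppose that $v\cdot g\equiv v'$, where $v'$ is a proper tail of $v$. Then $g$ maps the set of indices occurring in $v$ into itself, so $g=1$ by Lemma \ref{lem: aperiodic}(1). But the first letter of $v$ occurs fewer times in $v'$ than in $v$, a contradiction.

Call two rays equivalent if a tail of one is a translate of a tail of the other, and choose a representative of each equivalence class. Given a ray $u$ with representative $v$, write $u\equiv u_0u_1$ and $v\equiv v_0v_1$, where the tails $u_1$ and $v_1$ are translates. Put
\[\psi(u)=\psi(u_0)+\psi(v_0).\]
By the previous paragraph, $v_1$ determines $u_1$. Shortening $v_1$ changes both summands by the same amount, by Lemma \ref{lem: invariant}. So $\psi(u)$ is well defined. It is translation invariant, and $\psi(u)=\psi(u_{<j})+\psi(u_{\geq j})$ for every position $j$.

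\smallskip
\emph{Step 2: the set $\A^+$.} Let $j$ be a position of $u\in\A^+$. Each of $(u_{\le j})^{-1}$ and $u_{\geq j}$ is a ray or lies in $\A$. Put
\[\psi(u)=\psi\bigl((u_{\le j})^{-1}\bigr)+\psi(u_{\geq j}).\]
Recall that $\psi$ vanishes on letters. So replacing $j$ by $j'>j$ changes both summands by $\psi(u|_{[j,j']})$, and the value does not depend on $j$. This extends the previous definitions, and it is invariant under translation and inversion.

Suppose that $uv\in\A^+$ with $u$ and $v$ nonempty. Choose positions $j$ of $u$ and $j'$ of $v$. Then
\[\psi(uv)=\psi\bigl((u_{\le j})^{-1}\bigr)+\psi(u_{\geq j}v_{\le j'})+\psi(v_{\geq j'}).\]
The middle word lies in $\A$, where $\psi$ is additive. Therefore
\begin{equation}\label{eq: additive}
\psi(uv)=\psi(u)+\psi(v)\qquad\text{whenever }uv\in\A^+.
\end{equation}

\smallskip
\emph{Step 3: all reduced words.} Call positions $j\le j'$ of a reduced word $u$ equivalent if $u|_{[j,j']}\in\A$. The closure properties of $\A$ make this an equivalence relation whose classes are intervals. We call the corresponding subwords the \emph{blocks} of $u$. They lie in $\A^+$.

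Let $\mathcal T$ be the set of classes of infinite words in $\A^+$ under translation and inversion. By Lemma \ref{lem: aperiodic}(2), each class is a finite set of words. The blocks of $u$ are disjoint and each letter occurs finitely often in $u$, so only finitely many blocks belong to any one class. Counting them modulo $2$ gives a vector
\[\nu(u)\in(\Z/2\Z)^{\mathcal T}.\]
Finite blocks are not counted. The vector $\nu(u)$ does not change when $u$ is translated or inverted.

The coordinate vectors are linearly independent in the product $(\Z/2\Z)^{\mathcal T}$. Hence there is a linear functional $\Lambda$ on this product whose value on each coordinate vector is the value of $\psi$ on the corresponding class. Put $\Phi(u)=\Lambda(\nu(u))$. A word in $\A^+$ has at most one block, so $\Phi=\psi$ on $\A^+$.

Suppose that $uv$ is reduced. Its blocks are those of $u$ and of $v$, except that a last block $u'$ of $u$ and a first block $v'$ of $v$ may merge into one. If no blocks merge, then $\nu(uv)=\nu(u)+\nu(v)$. Otherwise
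\[\nu(uv)+\nu(u)+\nu(v)=\nu(u'v')+\nu(u')+\nu(v'),\]
and $\Lambda$ vanishes on the right side by \eqref{eq: additive}. In both cases $\Phi(uv)=\Phi(u)+\Phi(v)$.

For arbitrary reduced words $u$ and $v$, write $u\equiv u_0d$ and $v\equiv d^{-1}v_0$ as in Lemma \ref{lem: Eda}. Since $\Phi(d)=\Phi(d^{-1})$, we get
\[\Phi(u)+\Phi(v)=\Phi(u_0)+\Phi(v_0)=\Phi(u_0v_0).\]
Thus $\Phi$ defines a homomorphism on $\W$. It is translation invariant on reduced words, and hence on all words by Lemma \ref{lem: initial}.
\end{proof}

\section{Torsion in the homology shape kernel}

\begin{thm}\label{thm: main}
There is a two-dimensional Peano continuum $X\subset\R^3$ with $\check H_1(X)=0$ such that $\pi_1(X)$ retracts onto a subgroup of order two. In particular, $\Z/2\Z$ is a direct summand of $H_1(X)=K$.
\end{thm}

\begin{proof}
Let $X$ be the continuum of Section \ref{sub: continuum}. By Lemma \ref{lem: group}, the homomorphism $\Phi$ of Proposition \ref{prop: extension} descends to $\pi_1(X,o)$. The reduced form of $w$ lies in $\A$, so $\Phi(w)=\phi(w)=1$ by Lemma \ref{lem: w}. By Lemma \ref{lem: square}, $w^2=1$. Thus $1\mapsto w$ is a section of $\Phi\colon\pi_1(X,o)\to\Z/2\Z$. It remains a section after abelianizing. Finally $K=H_1(X)$, because $\check H_1(X)=0$.
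\end{proof}

Since $\Z^\N/\bigoplus_\N\Z$ is torsion-free, this disproves \cite[Conjecture 3]{CHKP}. Nesting infinitely many tubes gives much more torsion.

\begin{thm}\label{thm: large}
For every countable cardinal $\lambda$ there is a Peano continuum in $\R^3$ whose first \v Cech homology group is $\Z^\lambda$ and whose homology shape kernel has $(\Z/2\Z)^\N$ as a direct summand.
\end{thm}

\begin{proof}
For $j\in\N=\{1,2,\dots\}$, define $T_j$ by \eqref{eq: tube} with $\theta=\eta(1-\eta)e^{-|\xi|}/j$. These tubes are disjoint away from $\Gamma$, because $\gamma$ and the maps $\kappa_\theta$ with $\theta>0$ are injective. Put $X_\infty=B\cup\bigcup_j\im(T_j)$.

The proof of Lemma \ref{lem: group} applies to $X_\infty$. It is a Peano continuum with $\check H_1(X_\infty)=0$. Its fundamental group is the group of words in generators $z_{n,j}$ modulo the relations $u=u\cdot Z$, where translations act on the index $n$.

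For $E\subset\N$, the substitution $z_n\mapsto\prod_{j\in E}z_{n,j}$, with the product taken in increasing order, commutes with translations. So it induces a homomorphism $f_E\colon\pi_1(X)\to\pi_1(X_\infty)$. Similarly, sending each $z_{n,j}$ to $z_n$ for a fixed $j$, and deleting all other generators, induces $d_j\colon\pi_1(X_\infty)\to\pi_1(X)$. The composite $d_jf_E$ is the identity if $j\in E$, and is trivial otherwise. Hence
\[\Psi=(\Phi\circ d_j)_{j\in\N}\colon H_1(X_\infty)\to(\Z/2\Z)^\N\]
takes the class of $f_E(w)$ to the characteristic function of $E$. Therefore $\Psi$ maps the subgroup $\{\zeta\in H_1(X_\infty)\mid 2\zeta=0\}$ onto $(\Z/2\Z)^\N$. This subgroup is a vector space over $\Z/2\Z$, so $\Psi$ has a section. This proves the case $\lambda=0$.

For other $\lambda$, take a wedge of $\lambda$ circles in the open lower half-space, using the Hawaiian earring if $\lambda$ is infinite, and join it to $X_\infty$ by an arc. The groups $H_1$ and $\check H_1$ of the union are the direct sums of those of the two pieces, compatibly with the natural map. So the union has the required properties.
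\end{proof}

\end{document}
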